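\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\QQbar}{\overline{\QQ}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\cM}}
\newcommand{\Jbar}{\overline{J}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\cp}{\mathrm{cp}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ext}{Ext}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
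\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{A Calabi--Yau variety with good reduction at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Our purpose is to construct a scheme $X$, smooth and projective over~$\ZZ$,
all of whose fibres are Calabi--Yau varieties. Its relative dimension is~$11$.
Its number of points over $\FF_p$ is $P(p)-\tau(p)$ for every prime~$p$, where
$P$ is an explicit polynomial and $\Delta=\sum\tau(n)q^n$ is Ramanujan's cusp
form of weight~$12$. The precise statements are Theorems~\ref{thm:main}
and~\ref{thm:cohom}. We obtain $X$ as a compactified Jacobian over a moduli
space $B$ of curves of genus one with ten marked points. This base is
projective but singular. The heart of the proof is that, for a well chosen
stability condition, the total space of the Jacobian is smooth nevertheless. The
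main tools are the equations of Lekili and Polishchuk~\cite{LP} for pointed
curves of genus one, and the geometry of plane cubics through six points.

Two questions motivate this work. The first, going back to Shafarevich,
Grothendieck and Mazur~\cite[pp.~242--243]{Mazur}, asks which smooth
projective schemes over~$\ZZ$ exist. Fontaine and Abrashkin
\cite{Fontaine85,Fontaine93,Abrashkin} proved that there are no non-zero
abelian schemes among them, and that their Hodge numbers $h^{i,j}$ vanish for
$i\ne j$ and $i+j\le3$. So there are no Calabi--Yau varieties over~$\ZZ$ of
dimension $1$, $2$ or~$3$. Schr\"oer~\cite{Schroer} excluded Enriques surfaces,
and even the existence of a positive-dimensional example of non-negative
Kodaira dimension is recorded as open in~\cite{BMP}. The classical examples
have a polynomial number of points, and van den Bogaart and
Edixhoven~\cite{BE} showed that this forces the cohomology to be a sum of Tate
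twists. The stacks $\Mbar_{g,n}$, for which their theorem was designed, do
have more interesting cohomology: $\Delta$ occurs in that of $\Mbar_{1,11}$.
But this stack has non-trivial stabilisers, its coarse space is singular, and
its canonical bundle is not trivial.

The second question is due to Mazur and van Straten. It asks whether every
newform of weight~$k$ with rational coefficients is realised in a Calabi--Yau
variety over~$\QQ$ of dimension $k-1$. For~$\Delta$, Paranjape and
Ramakrishnan~\cite{PR} gave a singular variety with trivial canonical bundle,
birational to $\cM_{1,11}$, and pointed out the difficulty of finding smooth
models. Our $X$ is in the same birational class. It is smooth, projective and
rigid, and like $\Delta$ itself it has no bad primes.

\subsection*{Related work}
Over $\ZZ[1/6]$, the moduli spaces of Section~\ref{sec:curves} belong to the
family introduced by Smyth~\cite{Smyth1} and extended by Bozlee, Kuo and
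Neff~\cite{BKN} and by Blankers and Bozlee~\cite{BB}.
Lemma~\ref{lem:class}, and the idea of finding limits by blowing up and
contracting, are Smyth's. We give proofs because we need the primes $2$
and~$3$. Projectivity of such spaces with distinct marked points is treated in
\cite{Smyth2} and~\cite{BDP}. The compactified Jacobians are those of
Esteves~\cite{Esteves}, and the comparison of point counts by $p$-adic
integration is Batyrev's~\cite{Batyrev}. The new ingredients are the smoothness
criterion of Prop.~\ref{prop:local} and the choice of weights in
Lemma~\ref{lem:comb}, which makes that criterion compatible with projectivity.

\subsection*{Terminology, conventions}
A \emph{genus one curve} over~$S$ is a flat, proper, finitely presented family
$\pi\colon C\to S$ whose geometric fibres are reduced connected curves with
trivial dualising sheaf. Then $\lambda=\pi_*\omega_{C/S}$ is a line bundle and
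$\omega_{C/S}=\pi^*\lambda$. These curves form an algebraic stack~$\cG$, open
in the stack of all curves~\cite{Hall}. Smooth curves count as \emph{nodal}.

An \emph{$n$-marking} consists of sections $p_1,\dots,p_n$ of the smooth locus
that together meet every irreducible component of every geometric fibre. The
sections need not be disjoint. A marked curve over an algebraically closed
field defines two partitions of $\{1,\dots,n\}$. Two indices lie in the same
block of $\pt(C)$ if the corresponding points are equal, and in the same block
of $\cp(C)$ if these points lie on the same component. For a partition~$A$ we
write $i\sim_Aj$ if $i$ and $j$ lie in one block.

\section{Results}

\begin{theorem}\label{thm:main}
There is a scheme $X$, smooth and projective over~$\ZZ$ of relative
dimension~$11$, such that
$$\Omega^{11}_{X/\ZZ}\simeq\cO_X\;.$$
For every algebraically closed field~$k$, the variety $X_k$ is connected and
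simply connected, and $\rH^i(X_k,\cO)=0$ for $0<i<11$.
\end{theorem}

Define $P(t)=\sum_{i=0}^{11}P_it^i$ by $P_i=P_{11-i}$ and
$$(P_0,\dots,P_5)=(1,\;56,\;1849,\;34475,\;288465,\;885787)\;.$$
Let $\alpha_p$ and $\beta_p$ be the roots of $T^2-\tau(p)T+p^{11}$. Let
$V_{\Delta,l}$ be Deligne's two-dimensional $l$-adic
representation~\cite{Deligne69}, on which the geometric Frobenius at $p\ne l$
has these eigenvalues.

\begin{theorem}\label{thm:cohom}
The scheme $X$ constructed below satisfies
$$\#X(\FF_{p^r})=P(p^r)-\alpha_p^r-\beta_p^r$$
for all primes $p$ and all $r\ge1$. For every prime~$l$, as representations of
$\Gal(\QQbar/\QQ)$,
$$\rH^i(X_{\QQbar},\QQ_l)\simeq
\begin{cases}
\QQ_l(-i/2)^{P_{i/2}}&\text{for even $i$ with $0\le i\le22$,}\\
V_{\Delta,l}&\text{for $i=11$,}\\
0&\text{otherwise.}
\end{cases}$$
\end{theorem}

The dimension $11$ is conjecturally the smallest possible. Under the standard
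conjectures relating motives to automorphic forms, a smooth projective scheme
over~$\ZZ$ has no holomorphic forms of degree $1,\dots,10$; see
\cite{Mestre}, \cite[Thm.~F]{CL} and the discussion in~\cite{Chenevier}. Powers
of $X$ give examples with trivial canonical bundle in every dimension divisible
by~$11$.

\section{Some Results on Curves of Genus One}\label{sec:curves}

Let $k$ be algebraically closed and let $m\ge1$. Take $m$ projective lines with
coordinates $z_1,\dots,z_m$, and put $t_a=1/z_a$. Let $C_m$ be the curve
obtained by gluing the points $t_a=0$ to a single point with local ring
\begin{equation}\label{eq:ring}
R=\Bigl\{(g_a)\in\prod_ak[t_a]_{(t_a)}\;:\;g_1(0)=\dots=g_m(0),\quad
\sum_ag_a'(0)=0\Bigr\}\;.
\end{equation}
We call these curves \emph{additive}. The dualising sheaf of $C_m$ is generated
by $(dz_a)$. The automorphisms that preserve each component are the maps
$z_a\mapsto cz_a+b_a$.

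\begin{lemma}\label{lem:class}
A genus one curve over $k$ is smooth, or an $m$-gon of projective lines, or
isomorphic to~$C_m$, for some $m\ge1$.
\end{lemma}

\begin{proof}
Suppose $C$ is singular and let $\eta$ generate~$\omega_C$. On the
normalisation, $\eta$ is a differential without zeros whose polar divisor is the
conductor~$\mathfrak c$ (see \cite[Ch.~IV]{Serre}). So every component of the
normalisation is a projective line, on which $\eta$ has two simple poles or one
double pole.

Let $x$ be a singular point, with $r$ branches carrying a simple pole and $s$
carrying a double pole. As $C$ is Gorenstein, $\cO_x/\mathfrak c$ has dimension
$(r+2s)/2$. The space $\mathfrak m_x/\mathfrak c$ lies in the $s$-dimensional
radical of $\widetilde\cO_x/\mathfrak c$, and it is killed by
$g\mapsto\sum\Res(g\eta)$. If $s=0$, then $r=2$ and $x$ is a node. If $s>0$,
then $r+2s\le2s$. Hence $r=0$, and $\mathfrak m_x/\mathfrak c$ is the whole
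kernel of the residue map on the radical. In this case the components through
$x$ contain no other singular point, so $C\simeq C_s$. Finally, if all
singularities are nodes, then $C$ is a polygon.
\end{proof}

Consider a curve with a disjoint marking and a generator $\eta$ of~$\lambda$.
For $a\ne b$ there is, locally on the base, a section $h_{ab}$ of
$\cO(p_a+p_b)$ such that $h_{ab}\eta$ has residue $1$ at $p_a$ and $-1$
at~$p_b$. It is unique up to an additive constant. For distinct $a,b,c,d$ put
$$g_{ab,cd}=h_{ab}(p_c)-h_{ab}(p_d)\;.$$
The residue theorem, applied to $h_{ab}h_{cd}\eta$, gives
\begin{equation}\label{eq:recip}
g_{ab,cd}=-g_{cd,ab}\;.
\end{equation}

\begin{theorem}[{\cite[Thm.~A, Prop.~1.1.5, Cor.~1.1.8]{LP}}]\label{thm:LP}
For $l\ge3$, genus one curves with a disjoint $l$-marking and a generator
of~$\lambda$ are represented by an affine scheme $U_l$ of finite type
over~$\ZZ$.
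\begin{itemize}
\item[i)] Rescaling the generator defines a non-negative grading of
$\cO(U_l)$ with $\ZZ$ in degree zero. The vertex of this cone is $C_l$ with one
marked point on each component.
\item[ii)] The schemes $U_3$, $U_4$ and $U_5$ are affine spaces over~$\ZZ$.
The complement of the marking in the universal curve over $U_l$ is isomorphic
to~$U_{l+1}$.
\item[iii)] For $l\ge5$, the ring $\cO(U_l)$ is generated by the functions
$g_{ab,cd}$, which have degree one.
\end{itemize}
\end{theorem}

In~\cite{LP} the dualising sheaf is not assumed to be trivial. This makes no
difference, because triviality is an open, $\Gm$-invariant condition that holds
at the vertex.

By (ii) and induction, every $U_l$ is integral. The forgetful map $U_l\to\cG$
is smooth, and its image consists of the curves with at most $l$ components.
Hence $\cG$ is reduced and the smooth curves are dense in it. Part~(ii) also
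shows that $\cG$ and its universal curve are smooth over~$\ZZ$ along the curves
with at most four components. The same holds along the nodal
curves~\cite[\S1]{DM}.

\medskip

Let $n\ge5$. We call a set $\cQ$ of partitions of $\{1,\dots,n\}$
\emph{admissible} if it is closed under merging blocks, contains all partitions
with at most four blocks, and does not contain the partition into singletons.
Let $B_\cQ$ be the stack of $n$-marked genus one curves whose geometric fibres
satisfy
$$\pt(C)\notin\cQ\;,\qquad\text{and}\qquad
\cp(C)\in\cQ\ \text{ if $C$ is additive.}$$
These conditions are open, because it is an open condition for a curve to be
nodal, for two marked points to be distinct, and for two marked points to lie on
the same component. So $B_\cQ$ is smooth over~$\cG$ and of finite type
over~$\ZZ$, and it contains $\cM_{1,n}$ as a dense open substack.

\begin{proposition}\label{prop:proper}
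If $\cQ$ is admissible, then $B_\cQ$ is an integral scheme, proper over~$\ZZ$.
\end{proposition}

\begin{proof}
Given a geometric point, choose one index from each of the $l\ge5$ blocks of
$\pt(C)$. The corresponding points form a disjoint $l$-marking. It does not
define the vertex of~$U_l$, since $\pt(C)\ne\cp(C)$ when $C$ is additive. By
Thm.~\ref{thm:LP}(iii), the complement of the vertex in $[U_l/\Gm]$ is the
scheme $\Proj\cO(U_l)$. A neighbourhood of our point in $B_\cQ$ is therefore
open in a fibre power of the universal curve over $\Proj\cO(U_l)$. Hence $B_\cQ$
is a scheme. It is integral by the preceding remarks.

We check separatedness and properness by the valuative criteria. In these we
may take the generic point in~$\cM_{1,n}$, and we may extend the valuation
ring. So let $\Lambda$ be a complete discrete valuation ring with
uniformiser~$\varpi$ and algebraically closed residue field. Let $E$ be a smooth
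genus one curve over its fraction field, with distinct marked points and with
semi-stable reduction.

\emph{Existence of a limit.} Let $E_0$ be the minimal regular model of~$E$, and
let $\eta$ generate $\omega_{E_0/\Lambda}$. Define $E_{r+1}$ by blowing up the
finite set of closed points of $E_r$ that lie on the sections~$p_i$. These are
smooth points of the special fibre, so all special fibres are reduced. Let $A_r$
be the partition that records which sections meet in~$E_r$. The partitions $A_r$
become finer as $r$ grows, and eventually they consist of singletons.

Let $C^{(r)}$ be the normal projective model obtained from $E_r$ by contracting
the components that meet none of the sections~\cite[6.7, Thm.~1]{BLR}. Its
special fibre is generically reduced and has no embedded points, so it is
reduced. The form $\eta$ vanishes to order exactly $r$ along each of its
components. Thus $\varpi^{-r}\eta$ generates the reflexive sheaf
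$\omega_{C^{(r)}/\Lambda}$ in codimension one, and hence everywhere. So
$C^{(r)}$ is a marked genus one curve over~$\Lambda$.

On the normalised components of the special fibre, $\varpi^{-r}\eta$ has at most
simple poles if $r=0$, and a double pole if $r\ge1$. By Lemma~\ref{lem:class},
the special fibre is nodal for $r=0$ and additive for $r\ge1$. It has $\pt=A_r$,
and for $r\ge1$ it has $\cp=A_{r-1}$. Therefore $C^{(r)}$ lies in
$B_\cQ(\Lambda)$ for exactly one~$r$, the least with $A_r\notin\cQ$.

\emph{Uniqueness.} It is enough to show that any marked genus one curve $C$ over
$\Lambda$ extending $E$ is one of the~$C^{(r)}$. The surface $C$ is normal.
Define $s$ by the condition that $\varpi^{-s}\eta$ generates
$\omega_{C/\Lambda}$. Let $Z$ be a connected component of the smooth locus of
the special fibre, and let $p_i$ be a section meeting~$Z$. The open subscheme
$W=E\cup Z$ of $C$ is smooth over~$\Lambda$, so it maps to $E_0$ by the N\'eron
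property.

Suppose $W$ maps to~$E_j$. Then $\varpi^{-j}\eta$ is regular on $W$ near~$p_i$,
so $j\le s$. If $Z$ is contracted, its image is the closed point of the
section~$p_i$. The ideal of this point generates $\varpi\cO_W$, and so the map
lifts to~$E_{j+1}$. We thus reach a $j$ for which $Z$ is not contracted. Then
$Z$ defines the same valuation as the component of $E_j$ that meets~$p_i$, and
comparing orders of $\eta$ gives $j=s$.

So the components of the special fibres of $C$ and $C^{(s)}$ define the same
valuations. The normalised graph of the birational map between these two
surfaces is then finite over each of them. As both are normal, $C\simeq C^{(s)}$.
\end{proof}

\begin{proposition}\label{prop:proj}
Let $w_{ij}$, for $i<j$, be positive integers, and put
$w(A)=\sum_{i\sim_Aj}w_{ij}$. Let $\cQ$ be admissible. Suppose there is a
$c\in\QQ$ with $w(A)>c$ for $A\in\cQ$ and $w(A)<c$ for $A\notin\cQ$. Then
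$B_\cQ$ is projective over~$\ZZ$.
\end{proposition}

\begin{proof}
We write line bundles additively and allow rational coefficients. The bundle
$D_{ij}=p_j^*\cO(p_i)$ has a section $\delta_{ij}$ that vanishes exactly where
$p_i=p_j$, and on this locus $D_{ij}=-\lambda$. We shall prove that
$$L=c\lambda+\sum_{i<j}w_{ij}D_{ij}$$
is ample on every geometric fibre of $B_\cQ$ over~$\ZZ$. As $B_\cQ$ is proper,
this suffices.

We first produce some further sections. For $e\ge1$ the sheaf $\cO(ep_i)$ has no
$\rH^1$ on the fibres, so $\pi_*\cO(ep_i)$ is locally free of rank~$e$. As
usual, we obtain locally on the base functions $x$ and $y$, with poles of orders
$2$ and $3$ along~$p_i$, that satisfy a Weierstrass equation. Its invariant
$c_4$ and its discriminant are sections of $4\lambda$ and~$12\lambda$. At a
nodal curve the Weierstrass cubic is nodal, so one of the two is non-zero. The
division polynomials $\psi_2$ and $\psi_3$, evaluated at~$p_j$, are sections of
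$3(D_{ij}+\lambda)$ and $8(D_{ij}+\lambda)$. On an additive curve, let $z$ be
the coordinate on the component of~$p_i$, with $z(p_i)=0$. There we can take
$x=z^{-2}$ and $y=z^{-3}$, so that $\psi_2=2z^{-3}$ and $\psi_3=3z^{-8}$. Hence
one of $\psi_2(p_j)$ and $\psi_3(p_j)$ is non-zero if $p_j$ is a different point
on the same component.

Now let $Y$ be an integral closed subscheme of positive dimension in a geometric
fibre. We claim that a positive multiple of $L|_Y$ has a non-zero section that
vanishes somewhere. Induction on the dimension then gives $L^{\dim Y}\cdot Y>0$
for all~$Y$, and $L$ is ample by the Nakai--Moishezon criterion.

Let $C$ be the curve at the geometric generic point of~$Y$, and put $A=\pt(C)$.
Then
$$L|_Y=(c-w(A))\lambda+\sum_{i\not\sim_Aj}w_{ij}D_{ij}\;,\qquad c-w(A)>0\;.$$
If $C$ is additive, put $A'=\cp(C)$ and $t=(c-w(A))/(w(A')-w(A))$. Then $0<t<1$,
and we rewrite this as
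$$L|_Y=\sum_{i\not\sim_{A'}j}w_{ij}D_{ij}+
\sum_{i\sim_{A'}j,\ i\not\sim_Aj}w_{ij}
\bigl((1-t)D_{ij}+t(D_{ij}+\lambda)\bigr)\;.$$
In either case, a product of the sections above is a non-zero section of a
multiple of~$L|_Y$. Its factors include every $\delta_{ij}$ with $i\not\sim_Aj$,
and at least one section $\sigma$ that is $c_4$, the discriminant, or a value of
a division polynomial.

Suppose this product has no zero on~$Y$. Then representatives of the $l$ blocks
of~$A$ form a disjoint marking over all of~$Y$. We may regard $\sigma$ as a
homogeneous function of positive degree on~$U_l$. This gives a morphism,
injective on geometric points, from $Y$ to the affine open set $\sigma\ne0$ of
$\Proj\cO(U_l)$. That is impossible, because $Y$ is proper of positive
dimension.
\end{proof}

The automorphism group of an $m$-gon has dimension~$m$, and that of $C_m$ has
dimension $m+1$. So in each geometric fibre of $B_\cQ$ we have
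\begin{equation}\label{eq:dim}
\dim\{C\text{ is an $m$-gon}\}\le n-m\;,\qquad
\dim\{C\simeq C_m\}\le n-m-1\;.
\end{equation}
Let $\cK_n$ be the stack of irreducible nodal $n$-marked genus one curves. It is
the $(n-1)$-fold fibre power of the smooth locus of the universal curve
over~$\Mbar_{1,1}$. We write $B_n$ for $B_\cQ$ when $\cQ$ consists of the
partitions with at most four blocks.

\begin{lemma}\label{lem:canonical}
The canonical bundle of $\cK_n$ over $\ZZ$ is $\lambda^{\otimes(n-11)}$. The
scheme $B_n$ and its universal curve are smooth and proper over~$\ZZ$, with
geometrically irreducible fibres, and the canonical bundle of $B_n$ is
$\lambda^{\otimes(n-11)}$.
\end{lemma}

\begin{proof}
On $\Mbar_{1,1}$, the Kodaira--Spencer map identifies $\Omega^1(\log\infty)$
with $\lambda^{\otimes2}$, and the discriminant identifies $\cO(\infty)$ with
$\lambda^{\otimes12}$. Both statements hold over~$\ZZ$; see~\cite{DR}. So the
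canonical bundle of $\Mbar_{1,1}$ is $\lambda^{\otimes-10}$, and each further
point contributes a factor~$\lambda$.

The curves in $B_n$ are nodal or have at most four components. Smoothness
therefore follows from the remarks after Thm.~\ref{thm:LP}. By~\eqref{eq:dim},
the complement of $B_n\cap\cK_n$ has codimension at least two in every fibre
of~$B_n$. This gives the remaining assertions.
\end{proof}

In particular $B_{11}$ is smooth and proper over~$\ZZ$ with trivial canonical
bundle. But Prop.~\ref{prop:proj} cannot produce a smooth space with eleven
points. Indeed, $U_6$ is the cone over the Grassmannian $\mathrm{Gr}(2,5)$
(see~\cite{LP}), so smoothness forbids partitions with six blocks in~$\cQ$. A
partition of type $(6,1^5)$ joins $15$ pairs, while one of type $(3,3,3,2)$
joins only~$10$, and averaging shows that no weights can separate them as
required. We shall therefore use ten points, accept the singularities of the
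base, and replace the eleventh point by a sheaf.

\section{Some Results on Compactified Jacobians}

A \emph{polarisation} is a tuple $\phi=(\phi_1,\dots,\phi_n)$ of positive
rational numbers whose sum $d$ is an integer, while no other non-empty subsum is
an integer. For a set $S$ of indices put $\phi(S)=\sum_{i\in S}\phi_i$. Let $C$
be an $n$-marked genus one curve over an algebraically closed field. For a
subcurve $Z$ put $\phi(Z)=\sum_{p_i\in Z}\phi_i$. A torsion-free sheaf $F$
on~$C$, of rank one on every component, is \emph{stable} if $\chi(F)=d$ and
$$\chi(F_Z)>\phi(Z)\qquad\text{for all subcurves }\emptyset\ne Z\ne C\;.$$
Here $F_Z$ denotes $F|_Z$ modulo torsion. Equality can never occur.

Consider a marked curve over a scheme $T$ of finite type over~$\ZZ$. By
\cite[Thm.~A]{Esteves}, the \'etale sheaf associated to the functor of flat
families of stable sheaves is a proper algebraic space $\Jbar_\phi$ over~$T$.
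Our condition is Gieseker stability for the ample class $\sum\phi_ip_i$, so
$\Jbar_\phi$ maps to the projective moduli scheme of \cite[Thm.~4.1]{Langer}.
This map is proper and injective on geometric points, hence finite. Thus
$\Jbar_\phi$ is a projective $T$-scheme.

We define $J_\phi$ to be the normalisation of the closure in $\Jbar_\phi$ of the
part that lies over the smooth curves. It is projective over~$T$, and its
formation commutes with smooth base change.

\begin{lemma}\label{lem:nodal}
Suppose that $T\to\cG$ is smooth and that all fibres of the curve are nodal.
Then $\Jbar_\phi$ and $J_\phi$ are smooth over~$\ZZ$, and their fibres over $T$
have dimension at most one.
\end{lemma}

\begin{proof}
This is well known; compare~\cite{Faltings96}. On a curve there is no
obstruction to gluing local deformations. So it suffices to see that the pair
$(C,F)$ is unobstructed at a node where $F$ is not invertible. There $F$ is
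isomorphic to the maximal ideal~$\mathfrak m$. As $\Ext^1(\mathfrak m,\cO)=0$,
the inclusion $\mathfrak m\to\cO$ extends to every deformation of the pair. Such
a deformation is therefore a curve $xy=uv$ together with the ideal $(x-u,y-v)$,
for some $u$ and $v$ in the base ring. It lifts, because $u$ and $v$ do. Hence
$\Jbar_\phi$ is smooth over~$\ZZ$, and $J_\phi$ is a union of connected
components of it.

Invertible sheaves on a fixed curve depend on one parameter. The other sheaves
are direct images of line bundles on chains of projective lines, and these have
no moduli.
\end{proof}

We turn to additive curves. Given integers $e_1,\dots,e_m$, consider the line
bundle of multidegree $(e_a)$ on the normalisation of~$C_m$. Identify the sum of
its fibres over the singular point with~$k^m$. For a subspace $V\subset k^m$
that surjects onto every factor, let $F(e,V)$ be the sheaf on $C_m$ of sections
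whose values lie in~$V$. Write $V_S$ for the image of $V$ in~$k^S$.

\begin{lemma}\label{lem:additive}
Let $C=C_m$ with $m\ge2$, and let $Z_1,\dots,Z_m$ be its components. Write
$\phi(Z_a)=e_a+\mu_a$ with $e_a\in\ZZ$ and $0<\mu_a<1$, and put $r=\sum\mu_a$.
The stable sheaves that are not invertible are the $F(e,V)$ with $\dim V=r$ and
\begin{equation}\label{eq:git}
\dim V_S>\mu(S)\qquad\text{for all }\emptyset\ne S\subsetneq\{1,\dots,m\}\;.
\end{equation}
The fibre of $\Jbar_\phi$ at $C_m$ has dimension at most $1$ if $1\le m\le4$,
and at most $4$ if $m\le6$.
\end{lemma}

\begin{proof}
Let $R$ be as in~\eqref{eq:ring}, let $\widetilde R$ be its normalisation, and
put $t=(t_a)$. The stalk of a torsion-free sheaf of rank one is isomorphic to a
module $M$ with $R\subset M\subset\widetilde R$. Suppose there is a $g\in M$
that is not in~$R$. If all $g_a(0)$ are equal, subtract this constant from~$g$.
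If $g_a(0)\ne g_b(0)$, multiply $g$ by the element of $R$ that is $t_a$ on
branch~$a$, $-t_b$ on branch~$b$ and zero elsewhere. In both cases we obtain an
element of $M\cap t\widetilde R$ outside~$R$. Since $R\cap t\widetilde R$ has
codimension one in $t\widetilde R$, it follows that $M\supset t\widetilde R$.

So every non-invertible sheaf has the form $F(e',V)$. For
$Z=\bigcup_{a\in S}Z_a$ we have
$$\chi(F(e',V)_Z)=\sum_{a\in S}e'_a+\dim V_S\;.$$
Stability for $S=\{a\}$ and for its complement gives
$e'_a<\phi(Z_a)<e'_a+1$. Hence $e'=e$, and stability becomes $\dim V=r$ together
with~\eqref{eq:git}.

Condition \eqref{eq:git} prevents $V$ from splitting as a direct sum along
complementary sets of coordinates. So the orbit of $V$ under $\Gm^m$ has
dimension $m-1$, and the sheaves $F(e,V)$ depend on at most
$r(m-r)-(m-1)=(r-1)(m-r-1)$ parameters. For $m=1$ there is just one
non-invertible sheaf with $\chi=d$. Invertible sheaves depend on one parameter.
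The bounds follow.
\end{proof}

We call a polarisation $\mu=(\mu_1,\dots,\mu_6)$ \emph{central} if
$$0<\mu_a<1\;,\qquad\sum_a\mu_a=3\;,\qquad
\mu_a+\mu_b+\mu_c>1\quad\text{for all distinct }a,b,c\;.$$

\begin{proposition}\label{prop:local}
Let $\mu$ be central. Then the scheme $J_\mu$ associated to the universal curve
over $U_6$ is smooth over~$\ZZ$.
\end{proposition}

\begin{proof}
We shall cover $J_\mu$ by open subsets of $N\times\Aff^4$, where $N$ is a smooth
moduli space of six points in the plane.

\emph{The space $N$.} Consider the sextuples in $\PP^2_\ZZ$ such that, for every
non-empty proper subset~$S$, the points indexed by $S$ span a vector space of
dimension greater than $\mu(S)$. These are the stable sextuples for the
weights~$\mu$ in the sense of geometric invariant theory. Their quotient $N$ by
$\mathrm{PGL}_3$ is a separated scheme~\cite{Seshadri}. A stable sextuple is not
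contained in the union of a line and a point, so it contains four points in
general position. Hence $N$ is covered by open subsets of $(\PP^2_\ZZ)^2$. It is
integral and smooth over~$\ZZ$.

Since $\mu$ is central, no three points of a stable sextuple coincide and no
five are collinear. Thus any $j$ of the points span a vector space of dimension
at least~$j/2$. By the partition theorem of Horn, Rado and
Edmonds~\cite{Edmonds}, the six points can be divided into two
\emph{triangles}, that is, two non-collinear triples.

\emph{A finite morphism $\Jbar_\mu\to N\times U_6$.} There are no stable
invertible sheaves on the curve $C_6$ at the vertex. Indeed, every proper
subcurve $Z$ has $\chi(\cO_Z)=1$. Stability for single components and their
complements forces all degrees to be $0$ or~$1$. So exactly three components
have degree~$0$, and their union violates stability because $\mu$ is central.

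By Lemma~\ref{lem:additive}, the stable sheaves at the vertex are therefore the
$F=F(0,V)$ with $\dim V=3$ and with~\eqref{eq:git}. For these, $\rH^1(F)=0$ and
$\rH^0(F)=V$, and evaluation at the marked points is the inclusion
$V\subset k^6$. So the six evaluation maps define a point of~$N$, and this point
determines~$F$.

Now $\Jbar_\mu\to U_6$ is proper and $\Gm$-equivariant, and every non-empty
closed invariant subset of $U_6$ meets the vertex. So an invariant open subset of
$\Jbar_\mu$ that contains the fibre over the vertex is all of~$\Jbar_\mu$. Apply
this first to the locus where $\rH^1(F)=0$ and the evaluation maps define a
stable sextuple. We obtain a morphism $\Jbar_\mu\to N$. Apply it again to the
locus where $\Jbar_\mu\to N\times U_6$ is quasi-finite. We find that this
morphism, being proper, is finite.

\emph{Coordinates.} By symmetry it suffices to work over an open subset
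$N'\subset N$ on which $p_1,p_2,p_3$ and $p_4,p_5,p_6$ are triangles. Shrinking
$N'$, we choose homogeneous coordinates $x_1,x_2,x_3$ for which $p_1,p_2,p_3$
are the coordinate points, and vectors $v_4,v_5,v_6$ representing the other
three points. Let $\Aff^4$ be the space of matrices $G=(G_{ic})$, with
$1\le i\le3$ and $4\le c\le6$, whose columns have sum zero and whose last column
is zero. As $v_4,v_5,v_6$ form a basis, there are unique linear forms $\ell_i$
over $N'\times\Aff^4$ with
$$\ell_i(v_c)=G_{ic}\,x_i(v_c)\qquad(c=4,5,6)\;.$$
The cubic form
\begin{equation}\label{eq:cubic}
f=x_2x_3\ell_1+x_3x_1\ell_2+x_1x_2\ell_3
\end{equation}
then vanishes at all six points.

Conversely, if no three of the points are collinear, every cubic form vanishing
at them arises from a unique~$G$. Indeed, it can be written as
in~\eqref{eq:cubic}, uniquely up to $\ell_i\mapsto\ell_i+s_ix_i$ with
$\sum s_i=0$. The matrix $G_{ic}=(\ell_i/x_i)(p_c)$ has columns with sum zero,
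and there is just one choice of the $s_i$ that makes its last column vanish.

Let $W\subset N'\times\Aff^4$ be the dense open subset where no three points are
collinear and the cubic is smooth. Let $\Omega$ be the standard generator of
$\Omega^2_{\PP^2}(3)$. A line bundle of degree three embeds a smooth genus one
curve as a plane cubic, and a generator of $\lambda$ fixes the scale of its
equation. Therefore
$$C=\{f=0\}\;,\qquad\eta=\Res(\Omega/f)\;,\qquad F=\cO_C(1)$$
identifies $W$ with a dense open subscheme of the integral scheme~$J_\mu$,
compatibly with the maps to~$N$.

\emph{The map $W\to U_6$ extends to $N'\times\Aff^4$.} By
Thm.~\ref{thm:LP}(iii), we must show that each $g_{ab,cd}$ is regular on
$N'\times\Aff^4$. On the generic cubic we have
$\ell_3/x_3=-\ell_1/x_1-\ell_2/x_2$, so this function has poles only at $p_1$
and~$p_2$, and they are simple. In the chart $x_1=1$ we have
$\eta=dx_3/(\partial f/\partial x_2)$, and $\partial f/\partial x_2$ takes the
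value $\ell_3(p_1)$ at~$p_1$. So $(\ell_3/x_3)\eta$ has residue $1$ at~$p_1$, and
we may take $h_{12}=\ell_3/x_3$. Consequently $g_{12,cd}$ is regular wherever
$p_c$ and $p_d$ lie off the line through $p_1$ and~$p_2$.

This computation uses only that $f$ has regular coefficients and vanishes at the
coordinate points. A linear change of coordinates multiplies $\Omega$ by a unit.
Hence, for all distinct $a,b,c,d$, the function $g_{ab,cd}$ is regular wherever
$p_a,p_b,p_c$ and $p_a,p_b,p_d$ are triangles. By~\eqref{eq:recip} it is also
regular wherever $p_c,p_d,p_a$ and $p_c,p_d,p_b$ are triangles. At the remaining
points two different triples are collinear. This is a condition of codimension
two, because the two determinants are distinct irreducible polynomials. Since
$N'\times\Aff^4$ is normal, $g_{ab,cd}$ is regular everywhere.

\emph{Conclusion.} We have obtained a morphism
$N'\times\Aff^4\to N'\times U_6$. It is a closed immersion, because the entries
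of $G$ come from functions on~$U_6$:
$$G_{1c}=g_{23,c6}\;,\qquad G_{2c}=g_{31,c6}\;,\qquad G_{3c}=g_{12,c6}
\qquad(c=4,5)\;.$$
Its image is the closure of the image of~$W$. So the inverse image of $N'$ in
$J_\mu$, which is integral and finite over $N'\times U_6$, maps finitely and
birationally onto the normal scheme $N'\times\Aff^4$. This map is an
isomorphism.
\end{proof}

\section{Proof of the Main Theorem}

From now on $n=10$. Put $w_{1j}=5$ for $j>1$, and $w_{ij}=4$ for $1<i<j$. Define
$$\cQ=\{A\;:\;w(A)\ge33\}\;.$$
Put $\epsilon=1/100$ and
$$\phi_1=\tfrac12+9\epsilon\;,\qquad
\phi_2=\dots=\phi_{10}=\tfrac12-\epsilon\;.$$
For a set $S$ of $s$ indices we have
\begin{equation}\label{eq:phi}
\phi(S)=\begin{cases}s/2+(10-s)\epsilon&\text{if }1\in S,\\
s/2-s\epsilon&\text{if }1\notin S.\end{cases}
\end{equation}
So $\phi$ is a polarisation with $d=5$.

\begin{lemma}\label{lem:comb}
The set $\cQ$ is admissible. Every $A\in\cQ$ can be refined to a partition into
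six blocks $S_1,\dots,S_6$ such that the fractional parts of the $\phi(S_a)$
form a central polarisation.
\end{lemma}

\begin{proof}
Let $\nu(A)$ be the number of pairs joined by~$A$, and let $b$ be the size of the
block containing~$1$. Then $w(A)=4\nu(A)+b-1$. If $\nu(A)\le7$, then $b\le4$ and
$w(A)\le31$. Hence $A\in\cQ$ if and only if $\nu(A)\ge9$, or $\nu(A)=8$ and
$b\ge2$.

A partition with at most four blocks has $\nu\ge9$, except for the type
$(3,3,2,2)$, which has $\nu=8$ and $b\ge2$. It follows that $\cQ$ is admissible.
The types with at least five blocks and $\nu\ge8$ are
$$(6,1^4)\;,\quad(5,2,1^3)\;,\quad(4,3,1^3)\;,\quad(4,2,2,1,1)\;,\quad(5,1^5)\;,$$
with $\nu=15,11,9,8,10$ respectively. A partition of the fourth type lies in
$\cQ$ only if the index $1$ is in a block of even size.

Call a partition into six blocks \emph{good} if all its blocks have odd size, or
if exactly two have even size and one of these contains~$1$. Every $A\in\cQ$ has
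a good refinement. The type $(5,1^5)$ is already good. In the first three types,
split the even block into two odd ones. In the fourth, split in this way an even
block that does not contain~$1$. If $A$ has at most four blocks, first refine it
to four blocks; then $0$, $2$ or $4$ of them are even. If none is, split a block
of size at least three into three odd ones. If two are, split both into odd
blocks. If all four are, do this for two that do not contain~$1$.

It remains to see that the fractional parts $\mu_a$ for a good partition are
central. Their sum is an integer, and no other non-empty subsum is. If all blocks
are odd, every $\mu_a$ is within $9\epsilon$ of~$\frac12$, and we are done.
Otherwise let $s_1,\dots,s_6$ be the sizes, with $s_1$ and $s_2$ even and
$1\in S_1$. By~\eqref{eq:phi},
$$\mu_1=(10-s_1)\epsilon\;,\qquad\mu_2=1-s_2\epsilon\;,\qquad
\mu_a=\tfrac12-s_a\epsilon\quad(a\ge3)\;.$$
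These have sum~$3$. The smallest sum of three of them has the form
$1+(10-s_1-s_a-s_b)\epsilon$ with $3\le a<b$, and this exceeds~$1$.
\end{proof}

Let $B=B_\cQ$. By Prop.~\ref{prop:proj}, with $c=65/2$, it is projective
over~$\ZZ$. We define
$$X=J_\phi\;,$$
formed for the universal curve over~$B$. This is an integral scheme, projective
over~$\ZZ$, whose generic fibre has dimension~$11$.

\medskip

\emph{Smoothness.} Over the nodal curves, $X$ is smooth over~$\ZZ$ by
Lemma~\ref{lem:nodal}. Let $b$ be a geometric point of $B$ whose curve $C$ is
additive. Then $\cp(C)\in\cQ$. Choose a refinement $S_1,\dots,S_6$ of $\cp(C)$ as
in Lemma~\ref{lem:comb}, and write $\phi(S_a)=e_a+\mu_a$ with $e_a\in\ZZ$ and
$\mu$ central.

Let $T\to B$ be the scheme that parametrises a generator of $\lambda$ and six
distinct smooth points $q_1,\dots,q_6$, such that $q_a$ lies on the same
component as $p_i$ for every $i\in S_a$. The morphism $T\to B$ is smooth, and its
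image contains~$b$. The $q_a$ form a marking, and forgetting the $p_i$ gives a
smooth morphism $T\to U_6$. For every subcurve $Z$ of a geometric fibre over~$T$
we have $\phi(Z)=\sum_{q_a\in Z}(e_a+\mu_a)$. Hence
$F\mapsto F(-\sum e_aq_a)$ identifies the pull-backs to $T$ of $\Jbar_\phi$ and
of~$\Jbar_\mu$. It follows that
$$X\times_BT\simeq J_\mu\times_{U_6}T\;.$$
The right-hand side is smooth over~$\ZZ$ by Prop.~\ref{prop:local}. So $X$ is
smooth over~$\ZZ$ at all points over~$b$.

\medskip

\emph{The canonical bundle.} Let $X^\circ\subset X$ be the open subscheme of
invertible sheaves on irreducible nodal curves. Such a sheaf has the form
$\cO(4p_1+p_{11})$ for a unique smooth point~$p_{11}$. This identifies $X^\circ$
with an open substack of~$\cK_{11}$. On the complement of this substack at most
six of $p_1,\dots,p_{10}$ are distinct, so the complement has codimension at
least four.

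We bound the dimension of $X\setminus X^\circ$ in a geometric fibre over~$\ZZ$,
using \eqref{eq:dim} and Lemmas~\ref{lem:nodal} and~\ref{lem:additive}.
Non-invertible sheaves on $1$-gons contribute at most~$9$. The $m$-gons with
$m\ge2$ contribute at most $8+1$, and so do the curves $C_m$ with $m\le4$. The
curves $C_5$ and $C_6$ contribute at most $4+4$, and no $C_m$ with $m>6$ occurs.
Thus $X\setminus X^\circ$ has codimension at least two in every fibre. In
particular, the geometric fibres of $X$ are irreducible. By
Lemma~\ref{lem:canonical}, $\Omega^{11}_{X/\ZZ}$ is trivial on~$X^\circ$. As $X$
is regular, it is trivial on~$X$.

\medskip

\emph{The fundamental group.} By the two codimension estimates, $X(\CC)$ has the
same fundamental group as the orbifold $\cK_{11}(\CC)$. This is a quotient of the
fundamental group $(\ZZ^2)^{10}\rtimes\mathrm{SL}_2(\ZZ)$ of the part lying
over~$\cM_{1,1}$. A loop around the cusp in the zero section becomes trivial, and
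it represents $\bigl(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\bigr)$. The
conjugates of this matrix generate $\mathrm{SL}_2(\ZZ)$, and the coinvariants of
$\mathrm{SL}_2(\ZZ)$ on $\ZZ^2$ vanish. Hence $X(\CC)$ is simply connected. By
Grothendieck's specialisation theorem, every geometric fibre has trivial \'etale
fundamental group.

\medskip

\emph{The cohomology of the structure sheaf.} We work over an algebraically
closed field~$k$. In every characteristic, the groups $\rH^i(\cO)$ are birational
invariants of smooth proper varieties~\cite[Thm.~1]{CR}. So we may replace $X$ by
the universal curve $\pi\colon Y\to B_{10}$ of Lemma~\ref{lem:canonical}.

The variety $B_{10}$ is rational, by the following classical argument
(compare~\cite{Belorousski}). Embed a general curve in the plane by
$\cO(p_1+p_2+p_{10})$, and move $p_1,\dots,p_4$ to the standard frame. Then
$(p_5,\dots,p_9)$ is a point of $(\PP^2)^5$. This map has a rational inverse:
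nine general points lie on a unique cubic, which is smooth, and $p_{10}$ is its
third point on the line through $p_1$ and~$p_2$.

Hence $\cO_{B_{10}}$ has cohomology only in degree~$0$. We have
$\pi_*\cO_Y=\cO$ and $\mathrm R^1\pi_*\cO_Y=\lambda^{-1}$. By
Lemma~\ref{lem:canonical}, the latter is the canonical bundle of~$B_{10}$, so by
Serre duality it has cohomology only in degree~$10$. The Leray spectral sequence
now gives $\rH^i(Y,\cO)=0$ for $0<i<11$. Theorem~\ref{thm:main} is proved.

\section{The Cohomology}

We now prove Thm.~\ref{thm:cohom}. Let $q=p^r$, and let $K$ be the unramified
extension of $\QQ_p$ with residue field~$\FF_q$. A generator of the canonical
bundle of $\cK_{11}$ gives nowhere vanishing forms on both $X$ and~$B_{11}$. Both
schemes are smooth and proper over~$\ZZ$. By \cite[Thm.~2.2.5]{Weil}, the volumes
of $X(K)$ and $B_{11}(K)$ for these forms are $q^{-11}\#X(\FF_q)$ and
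$q^{-11}\#B_{11}(\FF_q)$. Both volumes can be computed on a common dense open
subscheme. Therefore
$$\#X(\FF_q)=\#B_{11}(\FF_q)\;.$$

Let $S(n,m)$ be the number of partitions of $n$ indices into $m$ blocks, and put
$[j]=(q^j-1)/(q-1)$. Let $a_n$ be the number of nodal $n$-marked genus one curves
over~$\FF_q$, each counted with weight $1/|\Aut|$. For $m\ge3$, the marked
$m$-gons with a given partition $\cp$ form $(m-1)!/2$ split tori of dimension
$n-m$. For $m\le2$ they form the quotient stack of one such torus by inversion.
Hence
\begin{equation}\label{eq:an}
\begin{split}
a_n=\sum_E\frac{\#E(\FF_q)^{n-1}}{|\Aut E|}
&+\frac12\sum_{m=1}^nS(n,m)\,(m-1)!\,(q-1)^{n-m}\\
&+\frac12\sum_{m=1}^2S(n,m)\,(q+1)^{n-m}\;,
\end{split}
\end{equation}
where $E$ runs over the elliptic curves over~$\FF_q$.

Let $\sigma_k(E)$ be the trace of Frobenius on $\mathrm{Sym}^k\rH^1(E)$.
Expanding in the two eigenvalues of Frobenius gives
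$$\#E(\FF_q)^s=\sum_{j,k\ge0}(-1)^k
\left(\binom s{j+k}\binom sj-\binom s{j+k+1}\binom s{j-1}\right)
q^j\,\sigma_k(E)\;.$$
By the Eichler--Shimura theory of~\cite{Deligne69}, the sum
$\sum_E\sigma_k(E)/|\Aut E|$ equals $q$ for $k=0$, equals $0$ for odd~$k$, equals
$-1$ for $k=2,4,6,8$, and equals $-1-\alpha_p^r-\beta_p^r$ for $k=10$. This
evaluates \eqref{eq:an} for $n\le11$.

Next consider markings of $C_m$ over $\overline\FF_q$ with a given partition
$\cp$ and with $\pt\ne\cp$. Up to the maps $z_a\mapsto cz_a+b_a$, they are the
points of a projective space of dimension $n-m-1$. So the number of
Frobenius-invariant classes with $m\le4$ is
$$b_n=\sum_{m=1}^4S(n,m)\,[n-m]\;.$$
Sorting curves by the partition $\pt$ gives $a_n+b_n=\sum_lS(n,l)\,u_l$, where
$u_l$ is the contribution of disjoint markings to $a_l+b_l$. For $n=1,2,3,4$ the
formulas above give the following values of $a_n+b_n$:
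$$q+1,\quad q^2+2q+2,\quad q^3+4q^2+5q+5,\quad q^4+7q^3+14q^2+15q+15\;.$$
Hence $u_l=[l+1]$ for $l\le4$. The points of $B_{11}$ account for the terms with
$l\ge5$, so
\begin{equation}\label{eq:count}
\#B_{11}(\FF_q)=a_{11}+\sum_{m=1}^4S(11,m)\bigl([11-m]-[m+1]\bigr)\;.
\end{equation}
Here $S(11,m)=1,\ 1023,\ 28501,\ 145750$ for $m=1,2,3,4$. The right-hand side is
$-\alpha_p^r-\beta_p^r$ plus a polynomial in~$q$. The table lists the
contributions to its coefficient of $q^i$ from the smooth curves, from the
polygons, and from the last sum in~\eqref{eq:count}.
$$\begin{array}{r|rrr|r}
i&\text{smooth}&\text{polygons}&\text{last sum}&P_i\\\hline
0&-511&512&0&1\\
1&-4553&4609&0&56\\
2&-17095&18943&1&1849\\
3&-33495&66946&1024&34475\\
4&-33210&292150&29525&288465\\
5&-9240&719752&175275&885787\\
6&12264&698248&175275&885787\\
7&12870&246070&29525&288465\\
8&4905&28546&1024&34475\\
9&825&1023&1&1849\\
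10&55&1&0&56\\
11&1&0&0&1
\end{array}$$
This proves the formula for $\#X(\FF_{p^r})$.

By purity~\cite{Deligne74}, these numbers determine the eigenvalues of Frobenius
in each degree, for every $p\ne l$. On $\rH^{2i}$ the only eigenvalue is~$p^i$,
with multiplicity~$P_i$. On $\rH^{11}$ the eigenvalues are $\alpha_p$
and~$\beta_p$, and the other odd groups vanish. Chebotarev's theorem gives the
asserted isomorphisms up to semi-simplification. The representation
$V_{\Delta,l}$ is irreducible~\cite[Thm.~2.3]{Ribet}, which settles degree~$11$.

In even degrees we use the argument of~\cite[\S4]{BE}. The representation
$\rH^{2i}(X_{\QQbar},\QQ_l)(i)$ is a successive extension of trivial ones. It is
unramified outside~$l$ and crystalline at~$l$. By \cite[Lemma~4.2]{BE}, a
potentially semi-stable extension of $\QQ_l$ by a trivial representation is
unramified. Induction on the length and Minkowski's theorem then show that our
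representation is trivial. This completes the proof of Thm.~\ref{thm:cohom}.

\begin{corollary}
The non-zero Hodge numbers of $X_\CC$ are
$$h^{11,0}=h^{0,11}=1\qquad\text{and}\qquad h^{i,i}=P_i\quad(0\le i\le11)\;.$$
In particular $X_\CC$ is rigid. The zeta function of the scheme $X$ is
$$\zeta_X(s)=L(\Delta,s)^{-1}\prod_{i=0}^{11}\zeta(s-i)^{P_i}\;.$$
\end{corollary}

\begin{proof}
In even degrees, combine Thm.~\ref{thm:cohom} with the Hodge--Tate
decomposition~\cite{Faltings88}. The only odd cohomology has dimension two, and
$h^{11,0}=h^{0,11}=1$ because the canonical bundle is trivial. For the same
reason the tangent bundle is isomorphic to~$\Omega^{10}$, so its first cohomology
group has dimension $h^{10,1}=0$. The last formula restates the point count.
\end{proof}

\end{document}
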